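# Knot homology via derived categories of coherent sheaves: all minuscule weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every simple Lie algebra we categorify the Reshetikhin–Turaev invariants of tangles with minuscule labels, using equivariant coherent sheaves on smooth projective convolution varieties. Each crossing acts by an explicit Cohen–Macaulay kernel. In types B and C the varieties come from a twisted affine Grassmannian. In these types the untwisted varieties proposed by Cautis and Kamnitzer also carry tangle invariants, but they categorify a different quantum group.

## 1. Introduction

This paper completes a program of Cautis and Kamnitzer for obtaining tangle invariants from the affine Grassmannian. We recall the program first and then state our results.

### 1.1. Categorification and the affine Grassmannian

Let $\mathfrak g$ be a complex simple Lie algebra. Reshetikhin and Turaev [RT] attach to a labelled, framed, oriented tangle $T$ a map $\psi(T):V_{\underline\lambda}\to V_{\underline\mu}$ between tensor products of $U_q(\mathfrak g)$-modules. We use the ribbon structure of [ST], which differs from the usual one only by signs. It gives the unknot the value $(-1)^{2\operatorname{ht}\lambda}\dim_qV_\lambda$.

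For minuscule labels, Cautis and Kamnitzer [CK] proposed lifting $\psi(T)$ to a functor between derived categories of $\mathbb C^\times$-equivariant coherent sheaves on the convolution varieties $Gr_{\underline\lambda}$ of the Langlands dual group. Their main theorem constructs such a tangle invariant for $\mathfrak{sl}_m$ with labels $\omega_1,\omega_{m-1}$.

The remaining minuscule labels in type A were treated in [CKL, C2]; see [CK2] for the K-theory. Webster [W1] categorified $\psi$ algebraically in all types. In types ADE, Aganagic [A1] proposed a construction on resolved slices, which are not projective, and Webster [W2] established it. Approaches to the non-simply-laced types by folding appear in [A2, BER].

### 1.2. The current paper

We define smooth projective varieties $Y_{\underline\lambda}$ for every $\mathfrak g$. In types ADE they are the $Gr_{\underline\lambda}$. Otherwise they come from the twisted affine Grassmannian of a simply-laced algebra $\tilde{\mathfrak g}\supset\mathfrak g$. Both kinds are iterated bundles, with the following fibres.

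| $\mathfrak g$ | $\tilde{\mathfrak g}$ | fibre of $Y_{\underline\lambda}$ | fibre of $Gr_{\underline\lambda}$ |
|---|---|---|---|
| $\mathfrak{sp}_{2n}$ | $\mathfrak{sl}_{2n}$ | $\mathbb P^{2n-1}$ | quadric $Q^{2n-1}$ |
| $\mathfrak{so}_{2n+1}$ | $\mathfrak{so}_{2n+2}$ | $OG(n,2n+1)$ | $LG(n,2n)$ |

Write $D(Y)$ for the bounded derived category of $\mathbb C^\times$-equivariant coherent sheaves, $K(Y)$ for its Grothendieck group, and $h$ for the Coxeter number.

**Theorem A** (Theorems 4.1 and 6.1). *Let $\mathfrak g$ be any simple Lie algebra. To each framed oriented tangle $T$ with minuscule labels one can attach a Fourier–Mukai functor $\Psi(T):D(Y_{\underline\lambda})\to D(Y_{\underline\mu})$, compatibly with composition. The isomorphism class of its kernel is an invariant of $T$. There are isomorphisms $K(Y_{\underline\lambda})\cong V_{\underline\lambda}$ over $\mathbb Z[q^{\pm1/h}]$ under which $[\Psi(T)]=\psi(T)$.*

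A change of framing only shifts $\Psi(T)$, and the semisimple case follows by taking products. The second theorem settles the original proposal in types B and C.

**Theorem B** (Proposition 7.1 and Theorem 7.2). *Let $\mathfrak g=\mathfrak{sp}_{2n}$ or $\mathfrak{so}_{2n+1}$, with $n\ge2$. The categories $D(Gr_{\underline\lambda})$ also carry a tangle invariant. It categorifies the invariant of $U_q(\tilde{\mathfrak g})$. No choice of cup and cap kernels on the natural correspondences gives the invariant of $U_q(\mathfrak g)$.*

We do not treat non-minuscule labels, and we do not compare our link homology with that of [W1].

The proof deforms $Y_{\underline\lambda}$ so that a crossing becomes a flop. As in [BR, C1], a Cohen–Macaulay kernel is then determined in codimension one. The kernels come from tilting bundles on analogues of the slices of [BFN] (section 3). These bundles and their endomorphisms are modelled on [W2]. We prove the tilting property without quantization, by degenerating to the conic modules of [BG], and this is what lets us treat twisted groups. A self-duality of the bundles gives a closed formula for the kernel.

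Sections 4 and 5 define $\Psi$ and check the relations. Section 6 computes the action on K-theory, using degree bounds like those for stable envelopes [O, D]. Section 7 proves Theorem B.

## 2. Geometric background

### 2.1. The varieties $Y_{\underline\lambda}$

Assume that $\mathfrak g$ has a minuscule weight. Normalize $(\alpha,\alpha)=2d_\alpha$ with $d_\alpha=1$ for short roots, and put $q_\alpha=q^{d_\alpha}$. Write $\mathfrak g=\tilde{\mathfrak g}^\sigma$, where $\sigma$ is a pinned automorphism of order $d$. Thus $d=1$ in types ADE and $d=2$ in the cases of the table.

Let $G$ be the adjoint group of $\tilde{\mathfrak g}$, and identify the weights of $\tilde{\mathfrak g}$ with its coweights. Let $\mathbb T$ be the maximal torus of $G^\sigma$ and $W$ its Weyl group. If $d=2$, let $\sigma$ act on the $z$-line by $z\mapsto -z$. Put $t=z^d$ and $\underline G=(\operatorname{Res}_{\mathbb C[z]/\mathbb C[t]}G)^\sigma$. For a root $\alpha$ of $\mathfrak g$, the sections of the corresponding root subgroup of $\underline G$ are $\mathbb C[z^{d_\alpha}]$.

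The affine Grassmannian $Gr$ of $\underline G$ at $t=0$ is the one studied in [Z]. Its spherical orbits $Gr_\nu$ and semi-infinite orbits $S^\pm_{\nu'}$ are indexed by dominant weights $\nu$ and by weights $\nu'$ of $\mathfrak g$. By [MV] and [ALRR, §3],
$$\dim Gr_\nu=2\operatorname{ht}\nu,\qquad \dim (Gr_\nu\cap S^-_{\nu'})\le\operatorname{ht}(\nu-\nu').\tag{2.1}$$
Away from $t=0$ the group is étale locally constant. Statements about such points therefore follow from the case $d=1$, applied to $\tilde{\mathfrak g}$.

Lift the Dynkin diagram of $\mathfrak g$ to a connected subdiagram of that of $\tilde{\mathfrak g}$. A minuscule weight $\lambda=\omega_i$ then lifts to a minuscule weight $\tilde\lambda$. Restriction $\tilde\mu\mapsto\mu$ is a bijection from the weights of $V_{\tilde\lambda}$ to $W\lambda$. The flag variety $X_\lambda=G/P_{\tilde\lambda}$ is homogeneous under $G^\sigma$ and has Fano index $h$. Put
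$$\tau_\mu(x)=(z-x)^{\tilde\mu}\quad(d=1),\qquad \tau_\mu(x)=(z-x)^{\tilde\mu}(-z-x)^{\sigma\tilde\mu}\quad(d=2).$$
Up to sign, conjugation by $\tau_\mu(x)$ multiplies the coordinate on the $\alpha$ root subgroup by $(z^{d_\alpha}-(\pm x)^{d_\alpha})^{\langle\mu,\alpha^\vee\rangle}$.

**Lemma 2.1.** *As $x$ varies, the orbits of $\tau_\lambda(x)$ under the arc group form the family $X_\lambda\times\mathbb A^1$.*

*Proof.* The map $g\mapsto g(x)P_{\tilde\lambda}$ is smooth and surjective, also at $x=0$. So the arcs with $g(x)\in P_{\tilde\lambda}$ form a flat group scheme. It fixes $\tau_\lambda(x)$ for $x\ne0$, hence for all $x$. By the conjugation formula the full stabilizer has the same Lie algebra. The two groups agree because parabolic subgroups are self-normalizing. ∎

We call the points of this orbit *modifications of type $\lambda$ at $x$*. The inverse of such a modification has type $\lambda^*=-w_0\lambda$, at $x$ or at $-x$.

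Let $\mathcal Y=\mathcal Y_{\underline\lambda}\to\mathbb A^n$ parametrize chains $L_0,\dots,L_n$ in the Beilinson–Drinfeld Grassmannian, where $L_0$ is trivial and $L_k$ is a modification of $L_{k-1}$ of type $\lambda_k$ at $x_k$. It is an iterated bundle with fibres $X_{\lambda_k}$. We define $Y=Y_{\underline\lambda}$ to be its fibre over $0$.

The components of the divisors $x_k^d=x_l^d$ will be called *diagonals*. Over their complement $\mathbb A^n_\circ$, the family is trivial with fibre $\prod X_{\lambda_k}$. Hence the image $\bar{\mathcal Y}$ of the map $L_\bullet\mapsto L_n$ does not change when the pairs $(\lambda_k,x_k)$ are reordered. We write $\mathcal Y'$ for a reordered family, and the index $k$ always stays with its strand. Arcs act on these spaces through a smooth jet group $\mathsf L$ over $\mathbb A^n$.

### 2.2. Line bundles

It is convenient to lift modifications to $G^+=(G_{sc}\times T_{sc})/Z(G_{sc})$, using the coweights $(\tilde\lambda,\tilde\lambda)$. This does not change $\mathcal Y$. The representation $\mathbf V_i=V^*_{\tilde\omega_i}\otimes\tilde\omega_i$ of $G^+$ has a lowest weight vector $\mathbf v_i$.

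Each modification gives a regular map $\mathbf V_i(L_k)\to\mathbf V_i(L_{k-1})$. If $\lambda_k=\omega_i$, this map has rank one at $x_k$, and we denote its image there by $\mathcal E_k^{-1}$. The $\mathcal E_k$ form a basis of $\operatorname{Pic}\mathcal Y$, and $\mathcal E_k^h$ is the determinant of the $k$th relative tangent bundle. We use this isomorphism to make $\mathcal E_k$ equivariant.

Let $\mathbb C^\times$ have character ring $\mathcal A=\mathbb Z[q^{\pm1/h}]$ and act on the function $z$ by $q^2$. We write $\{l\}$ for the twist by $q^l$, and we pass to finite covers of $\mathbb T$ when needed.

The $\mathbb T$-fixed points of $Y$ are indexed by $p=(\mu_1,\dots,\mu_n)\in\prod W\lambda_k$. Each extends to a fixed section of $\mathcal Y$. With $\nu_k=\mu_1+\dots+\mu_k$, we have
$$\mathrm T_pY=\sum_k\ \sum_{\langle\mu_k,\alpha^\vee\rangle=1}e^\alpha q^{2(\nu_{k-1},\alpha)},\qquad \mathcal E_k|_p=e^{\mu_k}q^{2(\nu_{k-1},\mu_k)}.\tag{2.2}$$

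### 2.3. The correspondences $X^i$ and $Z^i$

Suppose $\lambda_{i+1}=\lambda_i^*$. Let $\mathcal X^i\subset\mathcal Y$ be the locus where the $(i+1)$st modification is inverse to the $i$th, and let $X^i$ be its central fibre. Forgetting these two steps makes it an $X_{\lambda_i}$-bundle over the shorter convolution variety. On $\mathcal X^i$ we have $\mathcal E_{i+1}\cong\mathcal E_i^{-1}$ non-equivariantly, because $\mathcal E_i\mathcal E_{i+1}$ has trivial $\mathbb T$-weights by (2.2).

**Lemma 2.2.** *Every fibre of $\mathcal Y\times_{\bar{\mathcal Y}}\mathcal Y'\to\mathbb A^n$ has dimension at most $\dim Y$.*

*Proof.* It suffices to treat $x=0$. If $L\in S^-_\nu$, its modifications of type $\lambda$ lying in $S^-_{\nu+\mu}$ form a Schubert cell of dimension $\operatorname{ht}(\lambda-\mu)$. So the fibres of $Y$ and $Y'$ over $Gr_\nu$ have dimension at most $\operatorname{ht}(\sum\lambda_k-\nu)$. Now use (2.1). ∎

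Let $\mathcal Y'$ be obtained by exchanging strands $i$ and $i+1$. Let $\mathcal Z=\mathcal Z^i\subset\mathcal Y\times_{\mathbb A^n}\mathcal Y'$ be the closure of the graph of the identification over $\mathbb A^n_\circ$, and let $Z$ be its central fibre. To describe it we may take $n=2$. For $p=(\mu_1,\mu_2)$ put
$$\Sigma_p=\{\alpha:\langle\mu_1,\alpha^\vee\rangle=1,\ \langle\mu_2,\alpha^\vee\rangle=-1\}.$$

**Lemma 2.3.** *The map $\mathcal Z\to\mathbb A^2$ is smooth at each point $(p,p)$, and on a dense subset of every fibre. The tangent weights of $Y$, $Y'$ and $Z$ at these points agree, except that each $\alpha\in\Sigma_p$ contributes respectively*
$$\{e^\alpha,\ e^{-\alpha}q_\alpha^{-2}\},\qquad\{e^{-\alpha},\ e^\alpha q_\alpha^{-2}\},\qquad\{e^\alpha,\ e^{-\alpha}\}.$$

*Proof.* Fix $\alpha$, and put $u=z^{d_\alpha}$ and $n_k=\langle\mu_k,\alpha^\vee\rangle$. In the direction $\alpha$, the space $\mathrm T_pY$ has a basis vector $1$ if $n_1=1$, and a basis vector $u^{n_1}$ if $n_2=1$. The differential of $Y\to Gr$ sends these to their classes in $\mathbb C((u))/u^{n_1+n_2}\mathbb C[[u]]$. The same holds for $Y'$ with the indices exchanged. This gives the stated weights for $Y\times_{Gr}Y'$. Its tangent space thus has dimension $\dim Y$. Since $(p,p)\in\mathcal Z$, the family of fibre products equals $\mathcal Z$ and is smooth there.

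By the Bruhat decomposition, arc group orbits on $Y$ correspond to $W$-orbits on $W\lambda_1\times W\lambda_2$. Each has a unique representative $(\lambda_1,\mu_2)$ with $\mu_2$ dominant for the stabilizer of $\lambda_1$, and then $\lambda_1+\mu_2$ is dominant. So the preimage of each $Gr_\nu$ is a single orbit. Stabilizers are connected, so the part of $Y\times_{Gr}Y'$ over $Gr_\nu$ is irreducible. It contains some $(p,p)$, which proves density. ∎

Thus $\mathcal Z$ is regular in codimension one, and diagonals pull back to reduced divisors. For a Weil divisor $\Delta$, let $\mathcal O(\Delta)$ be the direct image of the corresponding line bundle on the smooth locus. Call $\Delta$ *exceptional* if its components are contracted in $\mathcal Y$. An exceptional principal divisor is zero, since $\mathcal Y$ is normal.

Let $K$ be the relative canonical divisor of $\mathcal Z\to\mathcal Y$. The line bundle $\mathcal J=\mathcal E_i^{-1}\otimes\mathcal E_i'$ is trivial over $\mathbb A^n_\circ$. Exactly one component over each diagonal is not exceptional. So $\mathcal J\cong\mathcal O(J)$ for a unique exceptional divisor $J$.

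Finally, fix a two-colouring $\xi_i\in\{0,1\}$ of the Dynkin diagram, and put $\xi_{\omega_i}=\xi_i$.

## 3. Slices and tilting bundles

### 3.1. The slices

Fix $\underline\lambda$ with $n\ge1$, and integers $m_i\ge0$. Put $m=\sum m_i$ and $\nu=\sum\lambda_k-\sum m_i\alpha_i$. In this section we work with $G^+$.

Let $\mathbb B$ be the space of tuples $(x,(A_i))$, where $A_i$ is monic of degree $m_i$ in $z^{d_i}$. Let $\eta$ be the rational section of the torus which acts on $\mathbf v_i$ by $A_i$ and agrees with $\prod\tau_{\lambda_k}(x_k)$ modulo the derived group. Put $f=\prod(t-x_k^d)$, and let $F\in\mathbb C[t]$ be the product of $f$ and the norms of the $A_i$.

Following [BFN], let $\bar{\mathcal W}\to\mathbb B$ parametrize those $g\in\underline G[t,f^{-1}]$ for which $gL_0\in\bar{\mathcal Y}$ and
$$g=u^+\eta u^-,\qquad u^\pm\in\underline U^\pm[t,F^{-1}],\qquad u^\pm(\infty)=1.$$
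Here $\underline U^\pm$ are the two standard unipotent subgroups. The poles of $g$ have bounded order, hence so do those of $u^\pm$. So $\bar{\mathcal W}$ is affine of finite type. Put $\mathcal W=\bar{\mathcal W}\times_{\bar{\mathcal Y}}\mathcal Y$.

Translation by $(u^+)^{-1}$ identifies $\mathcal W$ with the space of chains, trivialized off the zeros of $F$, which start in the $\underline U^+$ loop orbit of $1$ and end in the $\underline U^-$ loop orbit of $\eta$. This description is local on the $t$-line, so $\mathcal W$ *factorizes*. That is, étale locally on $\mathbb B$ it is a product of smaller slices, one for each cluster of coinciding zeros of $F$.

**Proposition 3.1.** *The maps $\bar{\mathcal W}\to[\mathsf L\backslash\bar{\mathcal Y}]$ are smooth, and jointly surjective as $\nu$ varies. The scheme $\mathcal W$ is smooth of relative dimension $2m$ over $\mathbb A^n$, and flat over $\mathbb B$.*

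*Proof.* Every $\mathsf L$-orbit contains a point $\eta L_0$, which gives surjectivity.

For smoothness we argue as in [MW]. Let $R\to R_0$ be a surjection of Artin local rings. Take $g_0\in\bar{\mathcal W}(R_0)$ and a lift $L\in\bar{\mathcal Y}(R)$ of $g_0L_0$. Trivializations on the affine line lift, so $L=gL_0$ for some lift $g$ of $g_0$. Each $\langle\mathbf v_i^*,g\mathbf v_i\rangle$ is a monic polynomial times a unit. After right multiplication by a polynomial section of the torus, we get $g=u^+\eta u^-$. Multiplying on the left and right by polynomial sections of $\underline U^\pm$, we arrange $u^\pm(\infty)=1$. All these factors are trivial over $R_0$, and they change $L$ only by an element of $\mathsf L(R)$. This proves smoothness.

The first order deformations of $g$ and the chain, with $x$ fixed, form an extension $E$ of a tangent space of $\mathcal Y_x$ by $\operatorname{Lie}\underline G$. By the previous paragraph, the tangent space of $\mathcal W_x$ is the cokernel of the injection $\operatorname{Lie}\underline U^+\to E/\operatorname{Lie}\underline B^-$. On multiples of a high power of $f$ this map is $\operatorname{Ad}g^{-1}$. Its determinant is that of $\operatorname{Ad}\eta^{-1}$ on $\operatorname{Lie}\underline U^+$, which has degree $-2\operatorname{ht}\nu$. So the cokernel has dimension $\dim Y-2\operatorname{ht}\nu=2m$.

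For flatness it now suffices to bound the dimension of the fibres over $\mathbb B$ by $m$. We may assume that there is one cluster. Translating by a very dominant weight and using (2.1) gives $\dim (S_0^+\cap S^-_{-\beta})\le\operatorname{ht}\beta$. Adding the dimensions of the Schubert cells from Lemma 2.2 gives the bound $m$. ∎

### 3.2. Coordinates

Introduce *black* indices $r$, with $m_i$ of them of colour $i$, and write $A_i=\prod_r(z^{d_i}-w_r)$. Call the indices $k=1,\dots,n$ *red*, and put $w_k=x_k$. Let $P=\mathbb C[w]$ and $\mathfrak S=\prod S_{m_i}$, so that $\mathbb B=\operatorname{Spec}P^{\mathfrak S}$. Let $\pi:\tilde{\mathcal W}\to\mathcal W$ be the base change to $P$.

Two black indices are *adjacent* if their colours are. A red index with $\lambda_k=\omega_i$ is adjacent to the black indices of colour $i$. For an adjacent pair let $Q_{rr'}=w_r-w_{r'}$, except that on the double edge the variable of short colour is squared.

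For $r$ black of colour $i$, let $y_r$ be the coefficient of $E_i\mathbf v_i$ in $g\mathbf v_i$, evaluated at $z^{d_i}=w_r$. For $k$ red, let $y_k$ be the section of $\mathcal E_k$ induced by $\mathbf v_i^*$.

**Lemma 3.2.** *Let $\mathfrak p\subset P$ be a prime of height one. Over $P_{\mathfrak p}$, the scheme $\tilde{\mathcal W}$ is the torus whose coordinates are the black $y_r$, and no $y_k$ vanishes. There are two exceptions.*

1. *If $\mathfrak p=(w_r-w_{r'})$ with $r,r'$ black of equal colour, one must adjoin $(y_r-y_{r'})/(w_r-w_{r'})$.*
2. *If $\mathfrak p=(Q_{rr'})$, the fibre is the union of two reduced divisors $D_{rr'}=\{y_r=0\}$ and $D_{r'r}=\{y_{r'}=0\}$. The coordinate ring is generated by Laurent monomials in $Q_{rr'}$ and the black $y$'s.*

*Proof.* Factorization multiplies $y_r$ by a unit $c(w_r)$, where the function $c$ depends only on the colour and the cluster. This does not affect the statement, so we may treat one cluster. It has at most two indices. If it has two, it lies away from $t=0$ and we may take $d=1$.

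If $A_j=1$, then $u^+\mathbf v_j$ and $\mathbf v_j^*u^-$ are polynomial, hence constant. So $g$ lies in the Levi subgroup of the black colours which occur. Without black indices the slice is a point.

With one black colour and no adjacent red index, $g$ is determined by the first column $(A,B)$ of an $SL_2$ matrix. Here $B$ is any polynomial of lower degree prime to $A$, and $y_r=B(w_r)$. This gives the generic case and (1). Two non-adjacent colours give a product.

For adjacent red and black indices, $g=\begin{pmatrix}z-w_r&y_k\\ y_r&1\end{pmatrix}$ with determinant $z-x_k$. Thus $y_ry_k=x_k-w_r$.

For adjacent black indices we are in $SL_3$. A point is a pair of orthogonal, nowhere vanishing vectors $(z-w_r,y_r,c)$ and $(c',-y_{r'},z-w_{r'})$. This means that $c'=-c\ne0$ and $y_ry_{r'}=cQ_{rr'}$. ∎

The scheme $\tilde{\mathcal W}$ is Cohen–Macaulay and flat over $P$, so the lemma shows that it is normal and irreducible. The lemma also shows that reordering the strands changes $\mathcal W$ only in codimension two.

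### 3.3. The sheaves $\mathcal M_a$

Define $\xi\in\mathbb R^{m+n}$ by $\xi_k=\xi_{\lambda_k}$ for red $k$, and $\xi_r=1-\xi_i$ for black $r$ of colour $i$. For $a\in\mathbb R^{m+n}$ put
$$D_a=\sum_{r,r'\text{ adjacent},\ \xi_r=1}\lfloor a_r-a_{r'}\rfloor D_{rr'},\qquad \mathcal M_a=\pi_*\mathcal O(D_a).$$
If $\xi_r=0$, replace $y_r$ by $y_r/\prod_{r'}Q_{rr'}$. Then $\operatorname{div}y_r=D_{\mathbf e_r}$ for every index, where $\mathbf e_r$ is the standard basis vector.

The *walls* are the hyperplanes $a_r-a_{r'}\in\mathbb Z$, for adjacent pairs and for black pairs of equal colour. The latter are *root walls*. We always take $a$ off the walls, and $\mathcal M_a$ depends only on its alcove. The *slope* of $a$ is its red part $s\in\mathbb R^n$. Since $\pi$ has trivial relative dualizing sheaf,
$$\mathcal M_{a+\mathbf e_k}\cong\mathcal M_a\otimes\mathcal E_k,\qquad\mathcal M_a^\vee\cong\mathcal M_{\xi-a}.\tag{3.1}$$

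Let $\hat{\mathfrak S}$ be the group generated by $\mathfrak S$ and the black $y_r$. It acts on $\mathbb R^{m+n}$, with $y_r$ translating by $-\mathbf e_r$. Each $g\in\hat{\mathfrak S}$ gives an isomorphism $\mathcal M_a\to\mathcal M_{ga}$. Elements of $H(a,b)=\operatorname{Hom}(\mathcal M_a,\mathcal M_b)$ are finite sums $\sum f_gg$ with $f_g\in\operatorname{Frac}P$. By reflexivity, $H(a,b)$ does not depend on the order of the strands.

Suppose that $a$ crosses a wall $\mathsf H$ for the pair $r,r'$. By Lemma 3.2, the following operator maps the old sheaf to the new one.

- For an adjacent pair with $\xi_r=1$, take $Q_{rr'}$ if $a_r-a_{r'}$ decreases, and $1$ if it increases.
- For a root wall, ordered so that $a_r-a_{r'}$ increases, take $(w_r-w_{r'})^{-1}(1-s_{\mathsf H})$, where $s_{\mathsf H}$ is the reflection in $\mathsf H$.

Let $\psi_g\in H(a,b)$ be $g$ followed by these operators along a minimal gallery from $ga$ to $b$. Then
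$$\psi_g=\phi(ga,b)\,g+\sum_{g'<g}f_{g'}g'.$$
Here $\phi$ is the product of the factors $Q_{rr'}$, $1$ and $(w_r-w_{r'})^{-1}$ over the separating walls. The order is the Bruhat order, generated by $s_{\mathsf H}g<g$ when a root wall $\mathsf H$ separates $ga$ from $b$.

**Lemma 3.3.** *For any choice of galleries, the $\psi_g$ form a basis of $H(a,b)$ as a left $P$-module.*

*Proof.* Let $g$ be maximal in the support of $\sum f_gg\in H(a,b)$. By induction it suffices to show that $f_g\in P\phi(ga,b)$. We check this at each height one prime $\mathfrak p$.

Outside case (1) of Lemma 3.2, the map $\pi$ is unramified and the conditions on a homomorphism can be checked term by term. They say exactly that $f_g\in P_{\mathfrak p}\phi(ga,b)$.

In case (1), let $s$ be the transposition of $r$ and $r'$. Homomorphisms are generated by functions, $\mathfrak S$ and $(w_r-w_{r'})^{-1}(1-s)$. They therefore lie in $\mathsf{NH}\cdot\hat{\mathfrak S}$, where $\mathsf{NH}$ is the nil-Hecke algebra over $P_{\mathfrak p}$ of the infinite dihedral group $\langle s,y_r/y_{r'}\rangle$. The standard basis of $\mathsf{NH}$ shows that the pole of $f_g$ has order at most the number of walls for $r,r'$ between $ga$ and $b$. ∎

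Call a slope $s$ *generic* if no difference $s_k-s_l$ with $k\ne l$ is an integer. Let $\mathcal M(s)$ be the sum of the $\mathcal M_a$ over the finitely many $\hat{\mathfrak S}$-orbits of alcoves meeting slope $s$. It depends only on the integers $\lfloor s_k-s_l\rfloor$. To see this, move all coordinates by an increasing homeomorphism of $\mathbb R$ which commutes with integer translation.

**Theorem 3.4.** *For generic $s$, the sheaf $\mathcal M(s)$ is a vector bundle with no higher self-extensions, and it generates $D_{qc}(\mathcal W)$.*

*Proof.* Choose $\theta\in\mathbb Z^n$ so that $\mathcal L=\bigotimes\mathcal E_k^{\theta_k}$ is very ample. Put $\Lambda=\mathbb Z^m\oplus\mathbb Z\theta$ and $\|u\|=\sum_{r,r'}|u_r-u_{r'}|$, summed over all pairs of indices.

If a root wall $\mathsf H$ separates $a$ from $b$, then $b-s_{\mathsf H}a$ lies strictly between $b-a$ and its linear reflection. By convexity,
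$$g'<g\ \Longrightarrow\ \|b-g'a\|<\|b-ga\|.\tag{3.2}$$

*Step 1: sections.* For $v=v^{\rm bl}+k\theta\in\Lambda$ with $k\ge0$, put $\phi_v=\phi(a,a+v)$. This does not depend on $a$. We claim that $\mathcal L^k$ has a section
$$z_v=\sum_{v'\in\mathfrak Sv}\phi_{v'}\,y^{v'^{\rm bl}}+(\text{terms indexed by vectors of smaller norm}).$$

Take $a_0=\epsilon\xi+\epsilon^2v$ and $a_1=v+\epsilon\xi-\epsilon^2v$, and give both the same much smaller generic perturbation. Then $D_{a_0}=0$ and $D_{a_1}=D_v$, and every root wall between $a_0$ and $a_1$ strictly separates $0$ from $v$. Apply $\psi_1\in H(a_0,a_1)$ to the function $1$, and multiply by $y^{v^{\rm bl}}$. The result is a section of $\pi^*\mathcal L^k$. Its only term of maximal norm is
$$\phi_v\,y^{v^{\rm bl}}\prod_{v_r>v_{r'}}(w_r-w_{r'}),$$
where the product is over black pairs of equal colour. Multiply by the remaining factors of the Vandermonde polynomial, antisymmetrize, and divide by the Vandermonde polynomial. This gives $z_v$, up to a non-zero constant.

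*Step 2: degeneration.* Let $a,b$ have the same slope. Moving them within their alcoves, we may assume that they are rational and that $b-ga$ never has a black coordinate equal to another coordinate. Filter
$$\mathsf N=\bigoplus_{k\ge0}H(a,b+k\theta)=\bigoplus_{k\ge0}\Gamma\big(\mathcal Hom(\mathcal M_a,\mathcal M_b)\otimes\mathcal L^k\big)$$
by giving the term $f_gg$ the degree $\|u\|$, where $u=b+k\theta-ga$. By Lemma 3.3 and (3.2), the $\psi_g$ give a $P$-basis of $\operatorname{gr}\mathsf N$.

Each such $u$ lies in a unique maximal cone $C$ of linearity of the norm on $\mathbb R^m\oplus\mathbb R_{\ge0}\theta$. We have $\|u+v'\|=\|u\|+\|v'\|$ exactly when $v'\in C$. In that case no wall is crossed twice, so the factors $\phi$ multiply. Hence
$$\operatorname{gr}\mathsf N=\bigoplus_{w\in\mathfrak S}\bigoplus_C P\otimes\mathbb C[(b-wa+\Lambda)\cap C].$$
Here $z_v$ acts by the monomial $\mathfrak Sv\cap C$, or by zero if this set is empty. So $\operatorname{gr}\mathsf N$ and $\mathsf N$ are finite over a polynomial ring $S$, generated over $P^{\mathfrak S}$ by finitely many of the $z_v$.

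Each $\mathbb C[(b-wa+\Lambda)\cap C]$ is a direct summand of $B=\mathbb C[(\frac1N\mathbb Z^m\oplus\mathbb Z\theta)\cap C]$ for suitable $N$. The ring $B$ is Cohen–Macaulay, by Hochster's theorem on normal semigroup rings. The section of $C$ at $k=1$ is a product of simplices and orthants. So $B$ is the section ring of an ample line bundle on a product of projective spaces and an affine space. Its local cohomology along the irrelevant ideal therefore vanishes in degrees $k\ge0$.

Both properties pass from $\operatorname{gr}\mathsf N$ to $\mathsf N$ through the Rees module. For the second, the degree $k$ local cohomology of the Rees module is bounded below in the Rees grading, and the Rees parameter acts surjectively on it, so it is zero.

The section ring of $\mathcal L$ embeds in $\mathsf N$, so it is finite over $S$. We conclude that $\mathcal Hom(\mathcal M_a,\mathcal M_b)$ has no higher cohomology and is Cohen–Macaulay, hence locally free. A reflexive module over a regular local ring is free if its endomorphism ring is free [AG, Theorem 4.4]. So each $\mathcal M_a$ is a vector bundle.

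*Step 3: generation.* Say that $a$ has *level* $\delta$ if its slope is $s+\delta\theta$. Let $\mathcal C_\delta$ be the localizing subcategory generated by the $\mathcal M_a$ of level $\delta$. It is locally constant off a discrete set of levels, and this set contains no integer. We will show that $\mathcal C_{\delta+\epsilon}\subset\mathcal C_{\delta-\epsilon}$ for small $\epsilon$. Then $\mathcal C_0$ contains $\mathcal M(s)\otimes\mathcal L^k$ for all $k\ge0$, and these bundles generate.

An alcove meeting level $\delta+\epsilon$ has a point $o$ of level $\delta$ in its closure. Let $\mathcal M_o$ be the sum of the $\mathcal M_c$ over all alcoves $c$ around $o$. Let $B_o\subset\operatorname{End}\mathcal M_o$ consist of the operators supported on the stabilizer $\hat{\mathfrak S}_o$. Let $e\in B_o$ be the sum of the idempotents $e_c$ of those alcoves which meet level $\delta-\epsilon$.

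Take $a$ of level less than $\delta$. Let $c(g)$ be the first alcove met by the segment from $o$ to $ga$. Every alcove around $o$ can be reached from $ga$ by a minimal gallery through $c(g)$. So Lemma 3.3 gives
$$\operatorname{Hom}(\mathcal M_a,\mathcal M_o)\cong\bigoplus_{g\in\hat{\mathfrak S}_o\backslash\hat{\mathfrak S}}B_oe_{c(g)},$$
and each term is a summand of $B_oe$. Hence the augmented bar complex
$$B_oe\otimes(eB_oe)^{\otimes\bullet}\otimes e\mathcal M_o\longrightarrow\mathcal M_o$$
becomes exact after applying $\operatorname{Hom}(\mathcal M_a\otimes\mathcal L^{-k},-)$, for every $k\ge0$. It is therefore exact, and $\mathcal M_o\in\mathcal C_{\delta-\epsilon}$. ∎

### 3.4. The kernel of a flop

Let $\mathcal W'$ be the slice for another ordering. The bundles $\mathcal M(s)$ and $\mathcal M'(s)$ have the same endomorphism algebra $A$. They define an equivalence with kernel
$$\mathcal K_s=\mathcal M(s)^\vee\otimes^L_A\mathcal M'(s)\quad\text{on }\mathcal W\times_{\mathbb A^n}\mathcal W'.$$
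For fixed $s$, these kernels compose as the reorderings do. Over $\mathbb A^n_\circ$ each is canonically the structure sheaf of the graph, compatibly with composition.

**Proposition 3.5.** *The kernel $\mathcal K_s$ is a Cohen–Macaulay sheaf without $\mathbb C[x]$-torsion. If the reordering exchanges $i$ and $i+1$, then $\mathcal K_s=\mathcal O(\Delta_s)$ on the pullback of $\mathcal Z^i$, where*
$$2\Delta_s=K+\big(2\lfloor s_i-s_{i+1}\rfloor+1-\xi_{\lambda_i}+\xi_{\lambda_{i+1}}\big)J.$$
*Moreover $\mathcal E_{i+1}^{-1}\otimes\mathcal E_{i+1}'\cong\mathcal O(-J)$.*

*Proof.* The equivalence is linear over $\bar{\mathcal W}$. By Lemma 2.2 the support of $\mathcal K_s$ has codimension at least $2m$, and its part over the diagonals has larger codimension.

Since $\mathcal K_s\in D^{\le0}$, we get $\mathcal K_s^\vee[2m]\in D^{\ge0}$. Up to a line bundle this is the inverse kernel, which also lies in $D^{\le0}$. By symmetry both kernels are sheaves. Thus they are Cohen–Macaulay of codimension $2m$, and they have no associated points over the diagonals.

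In the case of an exchange, $\mathcal K_s$ is therefore a rank one $S_2$ sheaf on the pullback of $\mathcal Z^i$. So it equals $\mathcal O(\Delta_s)$ for some divisor $\Delta_s$. This divisor is exceptional, because $\mathcal W=\mathcal W'$ over the complement of a codimension two subset of $\mathbb B$.

We claim that $\Delta_s$ depends only on $j=\lfloor s_i-s_{i+1}\rfloor$. Étale locally on $\mathbb B$, the sheaf $\mathcal M_a$ splits according to the ways of distributing the black indices among the clusters. Each summand depends only on the $\lfloor a_r-a_{r'}\rfloor$ within clusters. At the generic point of an exceptional divisor, $i$ and $i+1$ are the only red indices sharing a cluster. So the set of summands of $\mathcal M(s)$ there depends only on $j$, and hence so does the kernel. Write $\Delta_s=\Delta^{(j)}$.

The first part of (3.1), for $k=i$ and $k=i+1$, gives $\Delta^{(j+1)}=\Delta^{(j)}+J$ and the last assertion. The second part of (3.1) says that the transpose of $\mathcal K_s$ is inverse to $\mathcal K_{\xi-s}$. By Grothendieck duality, this inverse is $\mathcal O(K-\Delta_{\xi-s})$. Hence
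$$\Delta^{(j)}+\Delta^{(\xi_{\lambda_i}-\xi_{\lambda_{i+1}}-1-j)}=K,$$
and the formula follows. ∎

## 4. Functors from tangles

### 4.1. Generators and relations

We read diagrams downwards. A strand labelled $\lambda$ carries the weight $\lambda$ where it points down and $\lambda^*$ where it points up. Caps create two strands and cups remove two. A crossing has type $+$ or $-$ according to whether its left incoming strand passes over or under.

Two diagrams give the same framed tangle exactly when they are related by the following moves [FY, RT]:

- vertical isotopy of distant pieces;
- the Reidemeister moves (0), (II) and (III);
- the pitchfork moves;
- the framed move (I), which equates left and right curls of the same type.

### 4.2. The kernels

For a minuscule weight $\lambda$ put
$$c_\lambda=-\tfrac12(h+\xi_\lambda-\xi_{\lambda^*}).$$
This is an integer, since the distance between the nodes of $\lambda$ and $\lambda^*$ has the parity of $h$. To a cap and a cup with weights $(\lambda,\lambda^*)$ in positions $i,i+1$ we assign
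$$\mathcal G^i=\mathcal O_{X^i}\otimes\mathcal E_i^{c_\lambda},\qquad\mathcal F^i=\mathcal O_{X^i}\otimes\mathcal E_i^{c_{\lambda^*}}.$$
Each is twisted by a character $\{l\}$ depending only on the label and the orientation. These characters are fixed in Theorem 6.1.

To a crossing with incoming weights $(\lambda,\mu)$ we assign
$$\mathcal T^i(\pm)=\mathcal O_{\mathcal Z^i}\Big(\frac{K+cJ}2\Big)\{c\,(\lambda,\mu)\}\Big|_{x=0},\qquad c=\pm1-\xi_\lambda+\xi_\mu.$$
By Propositions 3.1 and 3.5, the divisor is integral and the sheaf is Cohen–Macaulay, hence flat over $\mathbb A^n$. The character is chosen so that on the smooth locus the square of the kernel is equivariantly $\omega_Z\otimes\omega_Y^{-1}\otimes\mathcal J^c$. In the setting of [CK], $J$ is the only exceptional prime divisor and the kernel is a line bundle on $Z$.

For a diagram $T$, let $\Psi(T)$ be given by the convolution of these kernels.

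**Theorem 4.1.** *The isomorphism class of the kernel of $\Psi(T)$ depends only on the framed oriented tangle $T$. A change of framing changes it by a shift.*

## 5. Invariance of $\Psi$

We write $\approx$ for isomorphism up to a character $\{l\}$.

### 5.1. Invariance under vertical isotopies and Reidemeister move (0)

Each kernel is defined in terms of a segment of the chain, and it leaves the ends of that segment unchanged. Kernels on disjoint segments therefore commute, by flat base change.

In a zigzag, $X^i$ and $X^{i+1}$ are cut out by sections of successive steps of the iterated bundle, so they meet transversely. Their intersection maps isomorphically onto the diagonal. The line bundles cancel because $\mathcal E_{i+1}\cong\mathcal E_i^{-1}$ there. Hence $\mathcal F^{i+1}*\mathcal G^i\approx\mathcal O_\Delta\approx\mathcal F^i*\mathcal G^{i+1}$.

### 5.2. Invariance under Reidemeister moves (II) and (III)

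**Proposition 5.1.** *We have $\mathcal T^i(\mp)*\mathcal T^i(\pm)\cong\mathcal O_\Delta$, and the kernels $\mathcal T^i(+)$ satisfy the braid relation, for all labels.*

*Proof.* Form the convolutions over $\mathbb A^n$. They are computed on fibre products lying over $\bar{\mathcal Y}$, so they commute with the smooth base changes of Proposition 3.1.

For the braid relation choose a generic $s$ with $s_{i+2}+1>s_i>s_{i+1}>s_{i+2}$. On any slice, each of the six crossings becomes $\mathcal K_s$, by Proposition 3.5. So both sides become the kernel $\mathcal K_s$ of the same reordering.

Thus both sides are sheaves without $\mathbb C[x]$-torsion. They are subsheaves of the direct image of the structure sheaf of the graph over $\mathbb A^n_\circ$. These subsheaves agree on a smooth cover, so they are equal. Now restrict to $x=0$. Move (II) is proved in the same way. ∎

The other forms of move (III) are formal consequences of these two relations.

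### 5.3. Invariance under the pitchfork move

**Proposition 5.2.** *We have $\mathcal T^i(\pm)*\mathcal G^{i+1}\approx\mathcal T^{i+1}(\mp)*\mathcal G^i$.*

*Proof.* We work in the family in which the two ends of the cap move together. We suppress the other strands, which contribute equally to both sides. Let the cap have weights $(\lambda,\lambda^*)$, and let the third strand have weight $\mu$.

Both sides are supported on the same variety $\mathcal Z$ of quadrilaterals. A quadrilateral has edges $L_0\to L_1$ and $L_3\to L_2$ of type $\lambda$, and edges $L_0\to L_3$ and $L_1\to L_2$ of type $\mu$. Let $A,A',B,B'$ be the classes of the bundles $\mathcal E$ on these four edges. By Proposition 3.5, $J=B'-B=A'-A$.

On each side, the cap correspondence is smooth over the stack which classifies the two crossing modifications. So each side is a rank one reflexive sheaf on $\mathcal Z$. Twice the class of the left side is
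$$\omega_{\mathcal Z}+h(B+A')+(\pm1-\xi_\mu+\xi_\lambda)J+2c_\lambda A'.$$
Twice the class of the right side is
$$\omega_{\mathcal Z}+h(B+A)-(\mp1-\xi_{\lambda^*}+\xi_\mu)J+2c_\lambda A.$$
The difference is $(h+\xi_\lambda-\xi_{\lambda^*}+2c_\lambda)J=0$.

The two sheaves agree off the diagonals. So they differ by a divisor $D$ lying over the diagonals, with $2D$ principal. A function with divisor $2D$ comes from the base, since the fibres are projective and connected. Diagonals pull back to reduced divisors, so $D$ is itself the divisor of a homogeneous function on the base. ∎

The pitchfork moves for cups follow from this and move (0).

### 5.4. Invariance under Reidemeister move (I)

Here we use Theorem 6.1, whose proof depends only on the relations already established.

*Proof of Theorem 4.1.* By Theorem 6.1, the two sides of each relation above induce the same non-zero map on K-theory. So each $\approx$ is an isomorphism.

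A curl is invertible, by the Whitney trick, and its kernel is supported on the diagonal. It is therefore a shifted line bundle on the diagonal [Hu, Lemma 4.5 and Corollary 5.23]. On K-theory it acts by the ribbon scalar. So the line bundle is a character, and this character is the same for left and right curls.

It remains to compare the homological shifts. These do not depend on the other strands. The figure-eight diagram with one crossing is the closure of a left curl and also of a right curl. A circle of either orientation has value $R\operatorname{Hom}(\mathcal O_{X^1},\mathcal O_{X^1})[\dim X_\lambda]$ up to a character. Indeed $c_\lambda+c_{\lambda^*}=-h$, and the normal bundle of $X^1$ has determinant $\mathcal E_1^{-h}$. The lowest cohomology of this complex is in degree $-\dim X_\lambda$. Evaluating the figure-eight in both ways shows that the two shifts agree. ∎

## 6. Grothendieck groups

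Let $V_\lambda$ have $\mathcal A$-basis $v_\mu$ for $\mu\in W\lambda$. The action is $E_iv_\mu=v_{\mu+\alpha_i}$, $F_iv_\mu=v_{\mu-\alpha_i}$ and $K_iv_\mu=q^{(\mu,\alpha_i)}v_\mu$, where vectors of other weights are zero. We use the coproduct $E_i\mapsto E_i\otimes1+K_i\otimes E_i$ and $F_i\mapsto F_i\otimes K_i^{-1}+1\otimes F_i$.

**Theorem 6.1.** *For a suitable choice of the characters on caps and cups, there are isomorphisms $K(Y_{\underline\lambda})\cong V_{\underline\lambda}$ under which every cap, cup and crossing induces its Reshetikhin–Turaev map.*

### 6.1. Degree bounds

Our kernels are also $\mathbb T$-equivariant. A kernel $\mathcal K$ acts on restrictions to fixed points by the matrix
$$M_{p'p}=\mathcal K|_{(p,p')}/\Lambda_p,\qquad \Lambda_p=\prod_{\chi\in\mathrm T_p^*Y}(1-\chi).$$
For a generic cocharacter $\gamma$ of $\mathbb T$, let $\operatorname{val}$ be the valuation given by the lowest $\gamma$-weight. Let $\ell_p$ be the product of the cotangent weights at $p$ of negative valuation. Put
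$$\kappa_p=\ell_p^{1/2}\prod_k(\mathcal E_k|_p)^{-\xi_{\lambda_k}/2},\qquad \hat M_{p'p}=M_{p'p}\,\kappa_p/\kappa_{p'}.$$
Only points with the same total weight $\nu$ are related. The matrix $\hat M$ of a generator in position $i$ is obtained from the two-strand matrix by the substitution $e^\alpha\mapsto e^\alpha q^{2(\nu_{i-1},\alpha)}$. So it suffices to study two strands.

**Lemma 6.2.** *For $\mathcal T(\pm)$ and $0\le\delta\le1$, we have $\operatorname{val}\hat M_{p'p}\ge\pm\delta\langle\gamma,\mu_1'-\mu_1\rangle$. For caps and cups, the non-zero entries of $\hat M$ have valuation $0$ and leading coefficient of the form $\pm q^l$.*

*Proof.* For a crossing, the block of weight $\nu$ can be computed on the slice $\mathcal W$. Indeed it is determined by the images of the powers of $\mathcal E_1$, and these commute with base change. On the slice the kernel sends $\mathcal M_a$ to $\mathcal M_a'$, up to a character, whenever $a$ has slope $s$ with $0<\pm(s_1-s_2)<1$.

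Put $\varepsilon_k(p)=\langle\gamma,\mu_k\rangle$. The $y_r$ are $\mathbb T$-eigenvectors. So there is an $\mathfrak S$-invariant linear form $\varphi$ such that $\operatorname{val}(\mathcal M_a|_p)-\varphi(a)$ is $\hat{\mathfrak S}$-invariant and increases by $\varepsilon_k(p)$ under $a\mapsto a+\mathbf e_k$. Let $c_p(s)$ be its infimum over all $a$ of slope $s$.

The $\mathbb T$-character of $\mathcal M_a$ is constant along the fixed section through $p$, so we may compute it at generic $x$. In particular $c_p$ is the same for $\mathcal W$ and $\mathcal W'$. At generic $x$ the two red indices lie in different clusters. Each summand of the fibre is unchanged when the coordinates of one cluster are translated by a real number. Hence $c_p$ is affine, and
$$c_p(s)=c_p(0)+\sum_ks_k\varepsilon_k(p).$$

Take $s$ very general, so that the $c_p(s)$ are distinct modulo $\mathbb Z$. For each fixed point $j$, the infimum $c_j(s)$ is attained at a point $o_j$ in the closure of an alcove $a_j$. The number $\operatorname{val}(\mathcal M_{a_j}|_p)-\varphi(o_j)$ is at least $c_p(s)$, and it is congruent to $c_j(s)$ modulo $\mathbb Z$. So it equals $c_p(s)$ exactly when $p=j$.

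Restrict to $\gamma$, with coordinate $\zeta$, and allow real powers of $\zeta$. We have shown that the matrix $(\zeta^{-c_p(s)-\varphi(o_j)}\mathcal M_{a_j}|_p)_{p,j}$ is invertible over the valuation ring. The same holds on $\mathcal W'$. Therefore
$$\operatorname{val}M_{p'p}\ge c_{p'}(s)-c_p(s).$$
The transposed kernel is the kernel of slope $\xi-s$ in the opposite direction. Applying the same bound to it gives
$$\operatorname{val}(M_{p'p}\Lambda_p/\Lambda_{p'})\ge c_p(\xi-s)-c_{p'}(\xi-s).$$
When we add the two inequalities, the constants $c_p(0)$ cancel. Since $\operatorname{val}\Lambda_p=\operatorname{val}\ell_p$, the result is the claim for $\delta=\pm(s_1-s_2)$. The general case follows by continuity.

For caps and cups, the $\mathbb T$-weights of the normal bundle $\mathcal N$ of $X=X^1$ are dual to those of $\mathrm TX$. Factor $\Lambda_p=\Lambda_X\Lambda_{\mathcal N}$ and $\ell_p=\ell_X\ell_{\mathcal N}$ accordingly. Then $\ell_{\mathcal N}/\ell_X=\mathcal E_1^h$ up to a power of $q$. The entries of $M$ are $\mathcal E_1^{c_\lambda}\Lambda_{\mathcal N}$ and $\mathcal E_1^{c_{\lambda^*}}/\Lambda_X$. The claim follows from the definition of $c_\lambda$. ∎

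### 6.2. The equivariant K-theory of $Y_{\underline\lambda}$

Take $\gamma$ dominant. By Lemma 6.2, each $\hat M$ has a limit $M^0$ as $\zeta\to0$. It is the constant term of the expansion in the $e^{\alpha_i}$, so it does not depend on $\gamma$. Identify $p$ with $v_{\mu_1}\otimes\dots\otimes v_{\mu_n}$. The substitution above does not affect the limit. So $M^0$ is the two-strand operator tensored with the identity.

**Proposition 6.3.** *There are isomorphisms $K(Y_{\underline\lambda})\cong V_{\underline\lambda}$ under which each generator acts by $M^0$.*

*Proof.* Take $\gamma$ sufficiently divisible. The group $K^{\gamma\times\mathbb C^\times}(Y)$ is free over $\mathcal A[\zeta^{\pm1}]$, with basis the classes $b_p$ of the closures of the attracting cells. Extend it to a vector bundle on $\mathbb P^1_{\mathcal A}$ as follows. A class $\mathcal F$ is regular at $0$ if all $\mathcal F|_p/\kappa_p$ are, and regular at $\infty$ if all $\mathcal F|_p\,\ell_p/\kappa_p$ are.

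Up to a power of $q$ and a character depending only on $\nu$, the factor $\kappa_p/\ell_p$ is the factor $\kappa_p$ for $-\gamma$. By Lemma 6.2 for $\pm\gamma$, the generators act by maps of these vector bundles.

The basis $b_p$ is triangular with respect to the fixed points. The restriction $b_p|_p$ is asymptotic to $\pm\ell_p$ at $0$ and to $1$ at $\infty$. So the bundle is an iterated extension of trivial line bundles, and hence it is trivial. This identifies its fibre $K(Y)$ at $\zeta=1$ with its fibre $V_{\underline\lambda}$ at $\zeta=0$, compatibly with all bundle maps. ∎

### 6.3. Comparison with representations

Let $R^\pm$ be the matrix $M^0$ of $\mathcal T(\pm)$, with the tensor factors indexed by strands.

**Lemma 6.4.** *Let $q^{(\cdot,\cdot)}$ act on $v_{\mu_1}\otimes v_{\mu_2}$ by $q^{(\mu_1,\mu_2)}$. Then*
$$R^+=q^{(\cdot,\cdot)}\Big(1+\sum_i(q_i-q_i^{-1})F_i\otimes E_i+\cdots\Big),$$
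$$R^-=q^{-(\cdot,\cdot)}\Big(1-\sum_i(q_i-q_i^{-1})E_i\otimes F_i+\cdots\Big).$$
*The omitted terms lower, respectively raise, $\mu_1$ by a sum of at least two simple roots.*

*Proof.* Triangularity follows from Lemma 6.2, applied to all generic dominant $\gamma$.

By Lemma 2.3, the fibre of the kernel at $(p,p)$ is $q^{c(\mu_1,\mu_2)}\prod_{\alpha\in\Sigma_p}q_\alpha^{-1}$. Substituting the tangent weights gives
$$\hat M_{pp}=q^{\pm(\mu_1,\mu_2)}\prod_{\alpha\in\Sigma_p,\ \alpha>0}\frac{1-q_\alpha^{-2}e^\alpha}{1-e^\alpha}\prod_{\alpha\in\Sigma_p,\ \alpha<0}\frac{1-q_\alpha^{2}e^{-\alpha}}{1-e^{-\alpha}}.\tag{6.1}$$
This gives the diagonal entries. It remains to find the entry from $s_ip$ to $p$ when $\mp\alpha_i\in\Sigma_p$. Put $y=e^{\alpha_i}$.

The matrix $M$ takes polynomials in $\mathcal E_1$ to Laurent polynomials. By Lagrange interpolation, the denominators of $M$ do not involve $q$. They also divide the $\Lambda_p$, so they are products of distinct factors $1-e^\alpha$. The same interpolation shows that $M_{pp}$ and $M_{p,s_ip}$ have opposite residues along the subtorus $y=1$.

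On this subtorus, $s_i$ matches the weights at $p$ with those at $s_ip$. It preserves their signs, except in the directions $\pm\alpha_i$. Hence $\kappa_{s_ip}/\kappa_p=q_i^{\mp1}$ there.

Now let $e^{\alpha_j}\to0$ for $j\ne i$. Then $\hat M_{p,s_ip}$ tends to $C(y)/(1-y)$, where $C$ is a Laurent polynomial in a root of $y$. Apply Lemma 6.2 with $\gamma$ on either side of the wall $\alpha_i=0$. The normalization of this entry on the two sides differs only by a power of $q$. We find that the limit is regular at $y=0$ and is $O(y^{-1})$ at infinity. So $C$ is constant. Comparing residues with (6.1) gives
$$C=-q_i^{\mp1}(1-q_i^{\pm2})\,q^{\pm(\mu_1,\mu_2)}=\pm(q_i-q_i^{-1})\,q^{\pm(\mu_1,\mu_2)}.\qquad∎$$

*Proof of Theorem 6.1.* We recover the quantum group from the crossings, in the manner of [FRT]. Pass an auxiliary minuscule strand across all the others using $R^+$. By sections 5.1–5.3, its matrix coefficients commute with crossings of the other strands. They commute with caps and cups up to a power of $q$ which is the same for all coefficients.

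The diagonal coefficient at a weight $\mu_0$ is $q^{(\mu_0,\nu)}$, where $\nu$ is the total weight of the other strands. Caps and cups preserve $\nu$, so that power of $q$ is $1$.

By Lemma 6.4, the coefficient from $\mu_0$ to $\mu_0-\alpha_i$ is
$$(q_i-q_i^{-1})\,q^{(\mu_0-\alpha_i,\,\nu+\alpha_i)}\sum_kK_i\otimes\dots\otimes K_i\otimes E_i\otimes1\otimes\dots\otimes1.$$
Every $i$ occurs for some $\mu_0$, so all generators commute with all the $E_i$. Using $R^-$, we see in the same way that they commute with the $F_i$. Thus they are $U_q(\mathfrak g)$-linear.

The tensor product of a lowest and a highest weight vector generates $V_\lambda\otimes V_\mu$. On this vector the crossing of type $+$ agrees with the standard braiding, by Lemma 6.4. So the two maps are equal. The crossing of type $-$ is the inverse.

For a label $\lambda$, use the cup on $(\lambda^*,\lambda)$ to identify $V_{\lambda^*}$ with $V_\lambda^*$, so that this cup is the evaluation map. The oppositely oriented cup is an invariant pairing with entries $\pm q^l$. It therefore differs from its Reshetikhin–Turaev map by a factor $\pm q^l$. By move (0), the caps differ from theirs by the same signs as the corresponding cups, and by powers of $q$.

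At $q=1$ a circle has the value $\int_{X^1}c_{\rm top}(\mathcal N)=(-1)^{\dim X_\lambda}\dim V_\lambda$. So the sign is $+$. We choose the characters on caps and cups to cancel the remaining powers of $q$. ∎

## 7. The untwisted varieties

In this section $\mathfrak g$ is $\mathfrak{sp}_{2n}$ or $\mathfrak{so}_{2n+1}$ with $n\ge2$, and $\lambda$ is its minuscule weight. We replace $\underline G$ by the constant adjoint group $G^\vee$ over the $z$-line. The convolution varieties are then the $Gr_{\underline\lambda}$ of [CK].

Section 2 and Proposition 3.1 hold with $z$ in place of $t$ and $z^{d_\alpha}$, and with the following changes.

- The Fano index of $Gr_\lambda$ is $2n-1$ or $n+1$ respectively. It replaces $h$ in the description of $\mathcal E_k$ and in $c_\lambda$.
- The tangent weights in (2.2) become $e^{\alpha^\vee}q^{2\langle\nu_{k-1},\alpha^\vee\rangle}$. So every $q_\alpha$ becomes $q$.
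- The power of $q$ in $\mathcal E_k|_p$ is unchanged. Its $\mathbb T$-weight drops by $d_i\alpha_i^\vee$ when $\mu_k$ drops by $\alpha_i$.

### 7.1. An obstruction

**Proposition 7.1.** *Suppose that the cap and cup kernels are pushed forward from the correspondences $X^i$, are pulled back when a strand is added on the right, and satisfy move (0). Then the class of the unknot is not a monomial multiple of $\dim_qV_\lambda$, for any identification of $\pm q$ with a rational power of the loop character.*

*Proof.* By move (0), the kernels for a single cap or cup are invertible objects on $X^1=Gr_\lambda$. So they are shifted line bundles. Loop rotation fixes $X^1$ and acts on $\mathcal N$ by a single character. The class of the unknot has the form
$$\pm\sum_j(-1)^j\chi(X^1,\mathcal L\otimes\Lambda^j\mathcal N^\vee).$$
This is a monomial times a polynomial of degree at most $\dim Gr_\lambda$ in that character. So the spread of its exponents is at most $\dim Gr_\lambda$ times the gap between the top two. For $\dim_qV_\lambda$ this ratio is
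$$(2\rho,\lambda)=\sum_{\alpha>0}d_\alpha\langle\lambda,\alpha^\vee\rangle>\sum_{\alpha>0}\langle\lambda,\alpha^\vee\rangle=\dim Gr_\lambda.\qquad∎$$

### 7.2. The invariant of the unfolded algebra

We label strands by the two lifts $\tilde\lambda$ and $\sigma\tilde\lambda$ of $\lambda$. On each strand, $\tilde\mu$ denotes the lift of $\mu\in W\lambda$ to a weight of the corresponding representation of $\tilde{\mathfrak g}$.

**Theorem 7.2.** *With these labels, Theorems 4.1 and 6.1 hold for the categories $D(Gr_{\underline\lambda})$ and the quantum group $U_q(\tilde{\mathfrak g})$.*

*Proof. Step 1: tilting bundles.* Now $Q_{rr'}=w_r-w_{r'}$ for every adjacent pair. Lemma 3.2 has one new case, a black pair with $d_r=1$ and $d_{r'}=2$, for which the Levi subgroup is $Sp_4$. A point consists of an incident line and plane, given by the nowhere vanishing vectors
$$(z-w_{r'})e_1+y_{r'}e_2+ce_3+c'e_4,\qquad(z-w_r)e_{12}+y_re_{13}+b(e_{14}-e_{23})+b'e_{24}.$$
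These conditions reduce to $c=b$, $c'=-b'\ne0$, $b'y_r=-b^2$ and $by_{r'}=b'Q_{rr'}$. So case (2) of the lemma holds, except that $y_r$ vanishes twice on $D_{rr'}=\{b=0\}$. Compare [NW].

Accordingly, in the definitions of $D_a$ and of the walls, replace $a_r-a_{r'}$ by $\max(d_r,d_{r'})(a_r-a_{r'})$. Red indices have $d_k=1$. After dividing by the appropriate powers of the $Q_{rr'}$, the function $y_r$ translates by $-\mathbf e_r/d_r$. Replace $\xi$ by an $\mathfrak S$-invariant vector with zero red part on which every linear form in $D_a$ equals $1$. It exists because the Dynkin diagram is a tree.

The proofs in section 3.3 and the first assertion of Proposition 3.5 are unchanged. A slope is now generic if no difference $s_k-s_l$ lies in $\frac12\mathbb Z$.

*Step 2: global kernels.* As before, $\Delta_s$ depends on $s$ only through $\lfloor2(s_i-s_{i+1})\rfloor$. We claim that its multiplicity along a divisor lying over $Gr_{\nu'}$ is the same for all such divisors in all slices.

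By factorization we may assume that there are two strands, and that there is a single cluster at the general point of the divisor. The proof of Proposition 3.1 realizes inside the slice every formal deformation $k_1gk_2$ with $k_1,k_2\in G^\vee$. For a general such deformation, each $A_i$ vanishes at $x_1$ to the same order as the whole matrix of $g$ on $\mathbf V_i$. This forces $\nu=\nu'$. In that slice, the preimage of $Gr_\nu$ for fixed $x$ is finite and $\mathbb T$-stable, so it is the point $\eta$. There is thus only one divisor to consider, which proves the claim.

We obtain divisors $\Delta^{(k)}$ on $\mathcal Z^i$, indexed by $k=\lfloor2(s_i-s_{i+1})\rfloor$. As in Proposition 3.5, they satisfy $\Delta^{(k+2)}=\Delta^{(k)}+J$ and $\Delta^{(0)}+\Delta^{(-1)}=K$.

Put $\xi_{\tilde\lambda}=0$ and $\xi_{\sigma\tilde\lambda}=-1$. Give each strand a slope close to $-\xi/2$, and perturb $s_i-s_{i+1}$ in the direction $\pm$. For labels $\tilde\lambda_1,\tilde\lambda_2$, the resulting divisor satisfies
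$$2\Delta=K\pm\tilde J+(\xi_{\tilde\lambda_2}-\xi_{\tilde\lambda_1})J.$$
Here $\tilde J=\Delta^{(0)}-\Delta^{(-1)}$ for equal labels, and $\tilde J=J-\Delta^{(0)}+\Delta^{(-1)}$ for unequal labels. Define
$$\mathcal T^i(\pm)=\mathcal O(\Delta)\big\{\pm(\tilde\lambda_1,\tilde\lambda_2)+(\xi_{\tilde\lambda_2}-\xi_{\tilde\lambda_1})(\lambda,\lambda)\big\}\big|_{x=0}.$$
Proposition 5.1 holds with the same proof.

*Step 3: matrices.* The bound of Lemma 6.2 now holds for $0\le\delta\le\frac12$. The computation (6.1) shows that the diagonal entry of $R^\pm$ at $p$ is $q^{\pm((\tilde\lambda_1,\tilde\lambda_2)-j)}$, where $j$ is the multiplicity of $\tilde J$ at $(p,p)$.

For the off-diagonal entries put $y=e^{\alpha_i^\vee}$. If $d_i=2$, the weight of $\mathcal J$ is $y^{\mp2}$, so $C(y)$ is constant as before. If $d_i=1$, the bounds only place the exponents of $C$ in $[0,\frac12]$. These exponents are congruent modulo $\mathbb Z$ to the exponent of $y$ in the normalizing ratio of the $\kappa$'s, which we now compute.

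For a step $\mu\to\mu-\alpha_i$ on one strand, the $\mathbb T$-weight of $\ell$ changes by $y^k$.

- For $\mathfrak{sp}_{2n}$, we have $k=2n-i-1$ for $e_i\to e_{i+1}$, and $k=i$ for $-e_{i+1}\to-e_i$.
- For $\mathfrak{so}_{2n+1}$ and $i=n$, the number $k$ counts the plus signs in $\mu$.

In both cases the parity of $k$ records which lift of $\alpha_i$ is subtracted from $\tilde\mu$. Changing the label exchanges the two lifts and multiplies $\kappa$ by $\mathcal E^{\pm1/2}$. So $C$ is constant if the two strands move by the same lift of $\alpha_i$, and it is a multiple of $y^{1/2}$ otherwise. Hence, apart from the diagonal factor, Lemma 6.4 holds with the sum taken over the simple roots of $\tilde{\mathfrak g}$.

*Step 4: multiplicities.* Consider equal labels. The component of $Z$ through $(p,p)$ is determined by $l=(\lambda,\lambda)-(\mu_1,\mu_2)$, which is its multiplicity in $J$. Write $j(l)$ for its multiplicity in $\tilde J$, so that $j(0)=0$.

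By triangularity, the submatrix of $R^+$ on the weights $\{\mu,\mu-\alpha_i\}$ satisfies the braid relation. For this $4\times4$ matrix the relation says that $q^{j(d_i)}-q^{-j(d_i)}=q-q^{-1}$. So $j(1)=j(2)=1$. This covers every $l$ for $\mathfrak{sp}_{2n}$.

For $\mathfrak{so}_{2n+1}$, the diagonal coefficient of an auxiliary strand at $\mu_0=\lambda$ commutes with the crossing. The non-zero entries for $\alpha_n$ then show that $j(l+1)-j(l)$ depends only on the parity of $l$.

In both types, therefore, $j(l)=\lceil l/2\rceil=(\tilde\lambda_1,\tilde\lambda_2)-(\tilde\mu_1,\tilde\mu_2)$. Since $(\mu_1,\mu_2)=(\tilde\mu_1,\tilde\mu_2)+(\tilde\mu_1,\sigma\tilde\mu_2)$, the last expression is also the multiplicity of $\tilde J$ for unequal labels. So the diagonal entries are $q^{\pm(\tilde\mu_1,\tilde\mu_2)}$, and Lemma 6.4 holds in full for $\tilde{\mathfrak g}$.

*Step 5: caps and cups.* The Fano index is odd exactly when $\tilde\lambda^*=\sigma\tilde\lambda$. So the exponents $c_{\tilde\lambda}$ and $c_{\sigma\tilde\lambda}$ are integers, and caps and cups are defined as before.

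In Proposition 5.2, the terms $\pm J$ become $\pm\tilde J$. Passing from one side of the pitchfork to the other negates one of the weights $\tilde\mu_k$. By Step 4 this negates $\tilde J$, up to a multiple of the preimage of the diagonal, which is principal. So these terms cancel as before. The remaining arguments of sections 5 and 6 apply with $\tilde{\mathfrak g}$ in place of $\mathfrak g$. ∎
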